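\documentclass[10pt,reqno]{amsart}
\usepackage[mathscr]{euscript}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\fr}{\mathfrak}
\newcommand{\cal}{\mathscr}
\newcommand{\op}{\operatorname}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Mod}{\textnormal{-}\textbf{Mod}}
\newcommand{\Bun}{\op{Bun}}
\newcommand{\QCoh}{\op{QCoh}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\HH}{\op{HH}}
\newcommand{\Poinc}{\op{Poinc}}
\newcommand{\Nilp}{\op{Nilp}}
\newcommand{\crit}{\op{crit}}
\newcommand{\Kil}{\op{Kil}}
\newcommand{\RG}{\op R\Gamma}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Quantum geometric Langlands duality near the classical limit}
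\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve of genus $g\ge 2$ in characteristic zero, and let $G$ be a semisimple group, with at most one simple factor of rank one if $g=2$. Zhao constructed a family of DG categories over the space $\op{Par}_{\check G}$ of quantum parameters and identified its fiber at level $\infty$ with $\QCoh(\op{LocSys}_{\check G})$. We determine this family on the entire formal neighborhood of $\infty$. We show that the geometric Langlands equivalence extends uniquely to a quantum Langlands equivalence over this neighborhood, and that Zhao's family gives the universal deformation of each block of $\QCoh(\op{LocSys}_{\check G})$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The classical limit} Let $k$ be an algebraically closed field of characteristic zero, $X$ a smooth connected projective curve of genus $g$ over $k$, and $G$ a semisimple group with Langlands dual $\check G$.

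\subsubsection{}
The geometric Langlands conjecture, formulated in \cite{AG15} and proved in \cite{GLC}, provides an equivalence
\begin{equation}\label{eq-glc}
\mathbb L_G:\cal D\Mod^{\crit}(\Bun_G)\xrightarrow{\sim}\op{IndCoh}_{\Nilp}(\op{LocSys}_{\check G}).
\end{equation}
According to Drinfeld and Stoyanovsky \cite{St06}, it should be one member of a family. For $G$ simple with lacing number $r$, the conjectural family identifies twisted $\cal D$-modules on $\Bun_G$ at the shifted level $c$ with twisted $\cal D$-modules on $\Bun_{\check G}$ at the shifted level $-1/(rc)$. The equivalence \eqref{eq-glc} should be its limit at $c=0$.

\subsubsection{}
Zhao \cite{Zh17} built a framework in which this limit makes sense. He compactified the space of levels to a space $\op{Par}_G$, defined a duality $\op{Par}_G\cong\op{Par}_{\check G}$, and constructed a family of quasi-twistings $\cal T_{\check G}^{\check\kappa}$ on $\Bun_{\check G}$ indexed by $\check\kappa\in\op{Par}_{\check G}$. His main theorem computes fibers of the family of module categories: they are twisted $\cal D$-modules at finite levels, and $\QCoh(\op{LocSys}_{\check G})$ at level $\infty$.

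This leaves two problems, both raised in \cite[\S1.2]{Zh17}. One is to renormalize the family so that $\op{IndCoh}_{\Nilp}$ appears at $\infty$. The other is to show that $\mathbb L_G$ deforms along the renormalized family. We solve both to all orders around $\infty$.

\subsection{What do we prove?} Our standing hypothesis is:
\begin{equation}\label{eq-star}\tag{$\star$}
g\ge 2,\text{ and if $g=2$ then $G$ has at most one simple factor of rank one.}
\end{equation}
It allows every simple group in genus $\ge2$ and every semisimple group in genus $\ge 3$, of any isogeny type.

\subsubsection{}
Put $S:=\op{Sym}^2(\fr g^*)^G$. For $b\in S$, let $\check\kappa(b)\in\op{Par}_{\check G}$ be the parameter dual to $\crit+b$. The map $b\mapsto\check\kappa(b)$ is an open embedding which sends $0$ to $\infty$.

Let $R$ be an Artin local $k$-algebra with maximal ideal $\fr m$ and residue field $k$, and let $b\in\fr m\otimes S$. We have two $R$-linear DG categories:
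$$
\cal C_b:=\cal D\Mod^{\crit+b}(\Bun_G),\qquad \cal Q_b:=\cal T_{\check G}^{\check\kappa(b)}\Mod.
$$
Their reductions modulo $\fr m$ are $\cal C_0$ and $\cal Q_0=\QCoh(\op{LocSys}_{\check G})$. The inverse of $\mathbb L_G$ restricts to a fully faithful functor $\Phi_0:\cal Q_0\to\cal C_0$, whose image consists of the \emph{tempered} objects. Let $\cal C_b^{\op{temp}}\subset\cal C_b$ be the full subcategory of objects with tempered reduction. We define the renormalized category by
$$
\cal Q_b^{\op{ren}}:=\op{Ind}\big\{\cal F\in\cal Q_b\ :\ \cal F\otimes_Rk\in\op{Coh}_{\Nilp}(\op{LocSys}_{\check G})\big\}.
$$
This definition involves only the group $\check G$.

\begin{mainthm}\label{thm-a}
Assume \eqref{eq-star}, and let $R$ and $b$ be as above.
\begin{enumerate}[(a)]
\item The functor $\Phi_0$ extends to an $R$-linear functor $\Phi_b:\cal Q_b\to\cal C_b$, which is an equivalence onto $\cal C_b^{\op{temp}}$. For $b'\in\fr m\otimes S$ different from $b$, it has no extension $\cal Q_b\to\cal C_{b'}$.
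\item Reduction identifies $\cal Q_b^{\op{ren}}\otimes_Rk$ with $\op{IndCoh}_{\Nilp}(\op{LocSys}_{\check G})$, and $\mathbb L_G$ extends to an $R$-linear equivalence
$$
\mathbb L_G^{(b)}:\cal D\Mod^{\crit+b}(\Bun_G)\xrightarrow{\sim}\cal Q_b^{\op{ren}}.
$$
\end{enumerate}
Both extensions are unique up to isomorphism. They can be chosen compatibly with base change, so they are defined over the formal completion of $\op{Par}_{\check G}$ at $\infty$.
\end{mainthm}

For $G$ simple and $R=k[c]/(c^n)$, part (b) is the quantum Langlands equivalence between the levels $c$ and $-1/(rc)$, modulo $c^n$, for every $n$.

\subsubsection{}
Our second result characterizes Zhao's family intrinsically. The category $\cal Q_0$ is a finite product of \emph{blocks} $\cal Q_0^e$, obtained by fixing a connected component of $\op{LocSys}_{\check G}$ and a character of $Z(\check G)$. Let $\cal Q_b^e\subset\cal Q_b$ consist of the objects whose reduction lies in $\cal Q_0^e$. By a \emph{deformation} of a DG category $\cal A_0$ over $R$, we mean a compactly generated $R$-linear DG category $\cal A$ together with an equivalence $\cal A\otimes_Rk\cong\cal A_0$.

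\begin{mainthm}\label{thm-b}
Assume \eqref{eq-star}. Each $\cal Q_b^e$ is a deformation of $\cal Q_0^e$. Every deformation of $\cal Q_0^e$ over $R$ is equivalent to $\cal Q_b^e$ for a unique $b\in\fr m\otimes S$.
\end{mainthm}

\subsubsection{What is not proved}
The full conjecture asks for an equivalence over all of $\op{Par}_G$, for every reductive group and every curve. We do not prove it. Our results are infinitesimal, and do not give the equivalence at any new closed point of $\op{Par}_G$. They also leave out the cases excluded by \eqref{eq-star}, and groups whose center has positive dimension.

\subsection{Relation to earlier work}

\subsubsection{}
The abelian prototype of quantum Langlands duality is the Fourier transform of Polishchuk and Rothstein \cite{PR01}. Travkin \cite{Tr16} proved a generic version for $\op{GL}_N$ in positive characteristic. Campbell, Dhillon and Raskin \cite{CDR21} proved local equivalences, and Bogdanova \cite{Bo26} constructed a Betti quantum Langlands functor. The preprint \cite{OA26} establishes the global equivalence for simple complex groups at each fixed $c\in\mathbb C\setminus\mathbb Q$. To our knowledge, the extension of \eqref{eq-glc} to the formal neighborhood of $c=0$ was not known for any nonabelian group. We use \cite{GLC} and \cite{Zh17} as inputs, but none of the quantum equivalences just listed.

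\subsubsection{}
Several ideas are borrowed. Deforming an equivalence by means of Hochschild cohomology is a known method for smooth projective varieties \cite{To09,HMS09}. Computing functions on $\op{LocSys}_{\check G}$ from the position of a Poincar\'e sheaf in the Harder--Narasimhan stratification is an idea of Gaitsgory and Raskin \cite[V]{GLC}. Lemma \ref{lem-kz} is the usual Knizhnik--Zamolodchikov connection. The match between Weyl modules and twisted Whittaker sheaves is the local conjecture of Lurie and Gaitsgory \cite{Ga08}, of which we need only a numerical shadow.

\subsection{Organization of this article} We collect the results that we quote in \S\ref{sec-families}, and set up the deformation theory in \S\ref{sec-deform}.

\subsubsection{The main idea}
Obstructions to extending $\Phi_0$ lie in $\HH^2(\cal Q_0)$. In \S\ref{sec-cohomology} we bound this space, using a vanishing theorem for tautological bundles on $\op{LocSys}_{\check G}$. It turns out that each obstruction can be cancelled by changing the level on $\Bun_G$, one block at a time.

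\subsubsection{The main challenge}
That argument matches the two families only up to an unknown formal change of the parameter $b$. To determine it, we attach an element of $R$, the \emph{conformal weight}, to certain families of objects parametrized by $X$. In \S\ref{sec-weights} we compute it twice. On $\Bun_G$ it comes from the degree of a determinant line bundle, and on $\Bun_{\check G}$ it is an eigenvalue of the Sugawara operator $L_0$. The answers agree exactly when the levels are dual. The theorems are deduced in \S\ref{sec-proof}.

\section{The two families}\label{sec-families}

In this section, we fix notation and state the results that will be used without proof. DG categories are cocomplete, functors between them are continuous, and $\Hom$ denotes the complex of morphisms.

\subsection{Notation}
Fix $T\subset B\subset G$. Write $Z$ for the center of $G$, $Z^\vee$ for its character group, and $\fr g_1,\dots,\fr g_s$ for the simple factors of $\fr g$. Let $\Lambda$ be the coweight lattice of $G$, which is also the weight lattice of $\check G$, and let $\rho$ be the half-sum of positive coroots. We write $\lambda\le\mu$ if $\mu-\lambda$ is a nonnegative \emph{rational} combination of positive coroots. For $b\in S$ and $\lambda\in\Lambda$, set
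$$
q_b(\lambda):=\tfrac12\,b(\lambda,\lambda+2\rho).
$$

We abbreviate $\op{LocSys}_{\check G}$ to $Y$. It is a quasi-compact stack with affine diagonal. Since $g\ge2$, it is a classical local complete intersection of pure dimension $(2g-2)\dim\check G$; see \cite[\S2.11]{BD} and \cite[V]{GLC}.

\subsection{Levels}

\subsubsection{}
The Killing forms $\Kil_j$ of the $\fr g_j$ form a basis of $S$. Let $\cal L_j$ be the line bundle on $\Bun_G$ with fiber $\det\RG(X,(\fr g_j)_{\cal P})^{-1}$ at $\cal P$. For $\kappa=\sum a_j\Kil_j$, the category $\cal D\Mod^\kappa(\Bun_G)$ consists of left modules over the differential operators on $\prod\cal L_j^{a_j}$. The critical level is $-\frac12\sum\Kil_j$. We fix a theta characteristic, and use the Pfaffian line bundle to identify the categories at the levels $\crit+b$ and $b$.

The same conventions apply to $\check G$. If $b$ is nondegenerate, the duality of \cite[\S2.2]{Zh17} makes $\check\kappa(b)$ the bilinear form determined by
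\begin{equation}\label{eq-dual-level}
(\check\kappa(b)-\crit)\big|_{\check{\fr t}}=-(b|_{\fr t})^{-1}.
\end{equation}

\subsubsection{}\label{sec-zhao}
We regard $S$ as an affine space. For an $R$-point $b$, the categories $\cal C_b$ and $\cal Q_b$ are formed by base change from the universal ones over $S$. We need three properties of Zhao's family. They hold over each open $U\subset\Bun_{\check G}$, compatibly with restriction.
\begin{enumerate}[(Z1)]
\item The category of modules over $S\times U$ has a conservative $\cal O_S$-linear forgetful functor to $\QCoh(S\times U)$, with a left adjoint $\mathbf{ind}$ \cite[\S3.6]{Zh17}.
\item The fiber at $b=0$ is $\QCoh(Y\times_{\Bun_{\check G}}U)$, and there $\mathbf{ind}$ is the pullback functor \cite[\S4.6, \S6.3]{Zh17}.
\item Where $b$ is nondegenerate, the family is $\cal D\Mod^{\check\kappa(b)}(U)$, and $\mathbf{ind}$ is induction of left modules \cite[\S5.4]{Zh17}.\footnote{This is stated there for simple groups. The general case follows because the Kac--Moody extension, with its splittings, is linear in the level, and the extension at a level $\Kil_j$ is pulled back from a simple quotient.}
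\end{enumerate}

\subsubsection{}
Put $\Pi:=\pi_1(G)\times Z^\vee$. Decomposing by components of $\Bun_G$ and by characters of $Z$, we get $\cal C_b=\prod_{e\in\Pi}\cal C_b^e$. It will be useful to let the level depend on $e$. For $\mathbf b=(b_e)\in\fr m\otimes S^\Pi$, set
$$
\cal C_{\mathbf b}:=\prod_{e\in\Pi}\cal C^e_{b_e}.
$$

\subsection{The Langlands equivalence}

\subsubsection{}\label{sec-glc}
The category $\op{IndCoh}_{\Nilp}(Y)$ is the ind-completion of $\op{Coh}_{\Nilp}(Y)$ \cite{AG15}. The inclusion of perfect complexes gives a fully faithful functor $\Xi:\QCoh(Y)\to\op{IndCoh}_{\Nilp}(Y)$, and $\Phi_0=\mathbb L_G^{-1}\circ\Xi$. Thus $\Phi_0$ preserves compact objects. Its right adjoint identifies the compact objects of $\cal C_0$ with the full subcategory $\op{Coh}_{\Nilp}(Y)\subset\QCoh(Y)$.

The connected components of $Y$ are the preimages of those of $\Bun_{\check G}$. They are indexed by $\chi\in Z^\vee$, in such a way that $\Phi_0$ sends sheaves on $Y^\chi$ to objects with central character $\chi$ \cite[V]{GLC}.

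\subsubsection{}
Let $D=\sum\nu_ix_i$, where the $x_i\in X$ are distinct and the $\nu_i\in\Lambda$ are dominant. Let $\cal N_D$ be the fiber of $\Bun_B\to\Bun_T$ over $\omega_X^\rho(-D)$, and $p_D:\cal N_D\to\Bun_G$ the projection. Each simple root $\alpha$ gives an extension class $\psi_\alpha:\cal N_D\to\op H^1(X,\omega_X)=\mathbb A^1$. Write $\exp$ for the pullback of the exponential $\cal D$-module along $\sum\psi_\alpha$. The \emph{Poincar\'e sheaf} is
$$
\Poinc_D:=(p_D)_!\exp.
$$
Let $V^\nu$ be the irreducible $\check G$-module of highest weight $\nu$, and $\cal V_D$ the vector bundle on $Y$ with fiber $\bigotimes_i(V^{\nu_i}_\sigma)_{x_i}$ at a local system $\sigma$.

By construction, $\Phi_0$ is given by the Hecke action on the vacuum sheaf $\Poinc_0$ \cite[I]{GLC}. The geometric Casselman--Shalika formula (\cite{FGV01}; see also \cite[\S5.3]{FR22}) therefore says that, up to a cohomological shift,\footnote{The other normalization of the Satake equivalence replaces $\nu_i$ by $-w_0\nu_i$. This affects none of our arguments.}
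\begin{equation}\label{eq-cs}
\Phi_0(\cal V_D)\cong\Poinc_D.
\end{equation}

\subsubsection{}
We also need this formula with a moving point; its version over the Ran space is in \cite[II]{GLC}. As $x$ varies, the $\cal V_{\lambda x}$ form a vector bundle $\cal V_\lambda$ on $X\times Y$, with a connection along $X$. The $\cal N_{\lambda x}$ form a stack $\cal N_\lambda$ with a map $p_\lambda:\cal N_\lambda\to X\times\Bun_G$. Then
\begin{equation}\label{eq-cs-family}
(\op{id}\otimes\Phi_0)(\cal V_\lambda)\cong(p_\lambda)_!\exp,
\end{equation}
up to a shift and a twist by a rank one local system on $X$. We denote the restriction of $\cal V_\lambda$ to $X\times Y^\chi$ by $\cal V_\lambda^\chi$.

\section{How to deform a functor?}\label{sec-deform}

This section contains the formal part of the argument. For an $R$-linear category $\cal A$, we write $\overline{\cal A}:=\cal A\otimes_Rk$, and a bar also denotes the reduction of objects and functors. We put $\HH^i:=\HH^i(\QCoh(Y))$.

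\subsection{D\'evissage}
In the next lemma, $R$ may also be a DG algebra $k\oplus I[1]$ with $\dim I<\infty$.

\begin{lem}\label{lem-devissage}
Let $F:\cal A\to\cal B$ be an $R$-linear functor.
\begin{enumerate}[(a)]
\item An object $a\in\cal A$ is zero, respectively compact, if and only if $\bar a$ is.
\item If $\overline F$ induces an isomorphism on $\Hom(\bar a,\bar a')$, then $F$ induces one on $\Hom(a,a')$. If $\overline F$ is fully faithful, then so is $F$, and its image consists of the objects whose reduction is in the image of $\overline F$.
\item If the partially defined left adjoint of $\overline F$ is defined on $\bar y$, then that of $F$ is defined on $y$, and its formation commutes with reduction.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\iota$ be the right adjoint of reduction. It preserves limits and colimits, and commutes with $F$. A composition series of $R$ gives each object $a$ a functorial finite filtration whose subquotients are shifts of $\iota\bar a$. Together with the identity $\Hom(a,\iota(-))=\Hom(\bar a,-)$, this proves (a) and the assertions on morphisms in (b). If $\bar y=\overline F(a_0)$, then $y$ is an iterated extension of shifts of $F(\iota a_0)$. This gives the description of the image.

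For (c), consider the functor $h:=\Hom(y,F(-))$. By assumption $h\circ\iota$ is corepresentable, so it preserves products. Filtering all the factors of a product simultaneously shows that $h$ preserves products. Being exact and accessible, $h$ is corepresented by some $a$. Then $\bar a$ corepresents $h\circ\iota$.
\end{proof}

Fix once and for all a quasi-compact open $U\subset\Bun_{\check G}$ containing the image of $Y$.

\begin{cor}\label{cor-generation}
Restriction to $U$ does not change $\cal Q_b$. The categories $\cal Q_b$ and $\cal C_{\mathbf b}$ are compactly generated.
\end{cor}
\begin{proof}
The first claim follows from (Z2) and Lemma \ref{lem-devissage}(b). Perfect complexes are compact generators of $\QCoh(U)$ \cite{DG13}, so by (Z1) their inductions are compact generators of $\cal Q_b$.

The same argument applies to twisted $\cal D$-modules on any quasi-compact open of $\Bun_G$. By \cite{DG15}, $\Bun_G$ is exhausted by such opens for which restriction has a left adjoint $j_!$ at $b=0$. By Lemma \ref{lem-devissage}(c), $j_!$ exists over $R$. The images of compact objects under these functors are compact generators of $\cal C_b$. The claim for $\cal C_{\mathbf b}$ follows by taking direct factors.
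\end{proof}

\subsection{Obstructions}
Let $R'\to R$ be a \emph{small extension}, that is, a surjection whose kernel $I$ is killed by the maximal ideal of $R'$. Set
$$
R^\sharp:=\tau^{\ge-1}(R\otimes_{R'}k)=k\oplus I[1].
$$
Then $R'$ is the homotopy fiber product $R\times_{R^\sharp}k$, functorially in the extension.

\begin{lem}\label{lem-patching}
For an $R'$-linear category $\cal A$, the functor
$$
\cal A\to\cal A_R\times_{\cal A_{R^\sharp}}\overline{\cal A}
$$
is fully faithful. If $\cal A=\cal C_{\mathbf b'}$, its image contains every object whose component in $\cal C_0$ is compact.
\end{lem}
\begin{proof}
The right adjoint takes the fiber product of the underlying objects of $\cal A$. The unit is an isomorphism because $R'=R\times_{R^\sharp}k$.

For $\cal C_{\mathbf b'}$, the counit can be tested on sections over affine schemes $W$ smooth over $\Bun_G$. Indeed, the functors $\Gamma(W,-)$ are jointly conservative, and they commute with both adjoints because they are $R'$-linear. A compact object of $\cal C_0$ has bounded sections over $W$, and by d\'evissage so does any lift to $R$. For complexes of modules bounded above, the counit is an isomorphism by derived Milnor patching \cite[Theorem 16.2.0.2]{Lu}.
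\end{proof}

\begin{lem}\label{lem-obstruction}
Let $\cal A$ be a deformation of $\QCoh(Y)$ over $R'$. Let $\Phi:\cal A_R\to\cal C_{\mathbf b}$ be an $R$-linear extension of $\Phi_0$, and let $\mathbf b'$ be a lift of $\mathbf b$ to $R'$.
\begin{enumerate}[(a)]
\item There is a class $o(\mathbf b')\in\HH^2\otimes I$ which vanishes if and only if $\Phi$ lifts to a functor $\cal A\to\cal C_{\mathbf b'}$. If $\HH^1=0$, the lift is unique up to isomorphism.
\item There is a linear map $\op{KS}:S^\Pi\to\HH^2$, independent of the above data, such that
$$
o(\mathbf b'+\beta)=o(\mathbf b')+\op{KS}(\beta)\quad\text{for all }\beta\in S^\Pi\otimes I.
$$
\end{enumerate}
\end{lem}
\begin{proof}
The map $R'\to R^\sharp$ factors through $k$, so both categories become constant over $R^\sharp$. The base change $\Phi^\sharp$ of $\Phi$ is thus an $R^\sharp$-module in the category of functors $\QCoh(Y)\to\cal C_0$. Its underlying object fits into a triangle
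$$
\Phi_0\otimes I[1]\to\Phi^\sharp\to\Phi_0.
$$
Since $\Phi_0$ is fully faithful, $\Ext^i(\Phi_0,\Phi_0)=\HH^i$. Let $o(\mathbf b')$ be the class of the triangle.

A splitting of the triangle amounts to an isomorphism $\Phi_0\otimes R^\sharp\cong\Phi^\sharp$ reducing to the identity. This in turn amounts to an $R'$-linear functor
$$
\cal A\to\cal C_{\mathbf b}\times_{\cal C_0\otimes R^\sharp}\cal C_0
$$
with components $\Phi$ and $\Phi_0$. By Lemma \ref{lem-patching}, such a functor sends compact objects into $\cal C_{\mathbf b'}$, and hence sends all objects there. Homotopy classes of splittings, if there are any, form a torsor under $\HH^1\otimes I$. This proves (a).

For (b), put $N:=(S^\Pi)^*$. Let $\op{KS}\in\HH^2\otimes N$ be the class attached to the extension $k\oplus N\to k$, the constant deformation, and the tautological level. Now consider the small extension $R'\times_k(k\oplus N)\to R$, the base change of $\cal A$, and the sum of $\mathbf b'$ and the tautological level. Our construction is functorial in the extension, so the resulting class in $\HH^2\otimes(I\oplus N)$ is $(o(\mathbf b'),\op{KS})$. Pushing it forward along $(\op{id},\beta):I\oplus N\to I$ gives the formula.
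\end{proof}

\subsection{Conformal weights}

\subsubsection{}
The first-order neighborhood of the diagonal of $X$ defines a natural transformation $\op{id}\to\omega_X[1]\otimes(-)$ on $\QCoh(X)$. Hence every $M\in\QCoh(X)\otimes\cal A$ has an \emph{Atiyah class}
$$
\op{at}(M)\in\Ext^1(M,\omega_X\otimes M),
$$
which is preserved by functors in the variable $\cal A$. Since $g\ne1$, the class $\op{at}(\omega_X)$ is a basis of $\op H^1(X,\omega_X)$. If $M$ underlies a left module over the differential operators on $\omega_X^a$, with $a\in R$, then $\op{at}(M)=a\cdot\op{at}(\omega_X)\otimes\op{id}_M$.

\subsubsection{}
Call $M_0\in\QCoh(X)\otimes\overline{\cal A}$ \emph{exceptional} if the functor $\cal F\mapsto\cal F\otimes M_0$ is fully faithful on $\QCoh(X)$. Let $M$ be a lift of such an object to $\QCoh(X)\otimes\cal A$. By Lemma \ref{lem-devissage}(b), the functor $\cal F\mapsto\cal F\otimes M$ is fully faithful on $\QCoh(X_R)$. Therefore
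$$
\Ext^1(M,\omega_X\otimes M)=\op H^1(X,\omega_X)\otimes R,
$$
and $\op{at}(M)=w\cdot\op{at}(\omega_X)$ for a unique $w\in R$.

\begin{lem}\label{lem-weight}
The element $w$ does not depend on the lift $M$.
\end{lem}
\begin{proof}
By Lemma \ref{lem-devissage}(b), any other lift has the form $\cal F\otimes M$, where $\cal F\in\QCoh(X_R)$ reduces to $\cal O_X$. Thus $\cal F$ is a line bundle with transition functions $\exp(f_{ij})$, for a cocycle $f_{ij}$ with values in $\cal O_X\otimes\fr m$. Its Atiyah class is represented by $df_{ij}$. It vanishes because $d:\op H^1(X,\cal O_X)\to\op H^1(X,\omega_X)$ is zero. We conclude by the Leibniz rule for Atiyah classes.
\end{proof}

We call $w$ the \emph{conformal weight} of $M_0$ in $\cal A$, and denote it by $\op{wt}_{\cal A}(M_0)$. It is compatible with base change in $R$. It does not change when $M_0$ is shifted or tensored with a line bundle of degree zero.

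\section{Coherent cohomology of $\op{LocSys}_{\check G}$}\label{sec-cohomology}

In this section, we produce exceptional objects and bound $\HH^i$ for $i\le2$. Only the assumption $g\ge2$ is needed.

\subsection{Tautological bundles}
Put $\mu_0:=(2g-2)\rho$. For $D=\sum\nu_ix_i$, write $\deg D:=\sum\nu_i$. Part (a) of the next result is essentially in \cite[V]{GLC}. We include its proof because it is also the first step towards (b).

\begin{prop}\label{prop-vanishing}
\begin{enumerate}[(a)]
\item $\RG(Y^\chi,\cal O)=k$ for every $\chi\in Z^\vee$.
\item If $D\ne0$ and $\deg D\le2\mu_0$, then $\RG(Y,\cal V_D)=0$.
\end{enumerate}
\end{prop}

We use two facts from \cite[\S7]{DG15}. For dominant $\theta$, the bundles of Harder--Narasimhan type $\le\theta$ form an open substack $\Bun_G^{(\le\theta)}$. If $\theta$ is moreover regular, the stack of $B$-bundles of degree $\theta$ maps isomorphically onto the closed stratum of bundles of type $\theta$ in it.

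\begin{proof}
\emph{Step 1: the vacuum sheaf.} The stack $\cal N_0/T$ is closed in the stack of $B$-bundles of degree $\mu_0$, hence in $\Bun_G^{(\le\mu_0)}$. So $\Poinc_0$ is the $!$-extension of $\pi_!\exp$, where $\pi:\cal N_0\to\cal N_0/T$.

Let $\ell$ be the rank of $G$. Since $\op H^1(X,\omega_X^n)=0$ for $n\ge2$, the map $(\psi_\alpha):\cal N_0\to\mathbb A^\ell$ is a tower of gerbes under vector groups. It therefore identifies $\cal D$-modules on $\cal N_0/T$ and on $\mathbb A^\ell/T$, where $T$ acts through the simple roots.

Up to a shift, the pullback of $\pi_!\exp$ to $\mathbb A^\ell$ is the Fourier transform of the $!$-pushforward of the constant sheaf along $T\to\mathbb G_m^\ell\subset\mathbb A^\ell$. That pushforward is a sum, indexed by $Z^\vee$, of exterior products of $!$-extended Kummer sheaves. On $\mathbb A^1$, the Fourier transform of a $!$-extended Kummer sheaf is a $*$-extended Kummer sheaf, also when the monodromy is trivial. We conclude that $\pi_!\exp$ is the $*$-extension of a shift of the regular representation of $Z$ from $\mathbb G_m^\ell/T=\op BZ$.

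Hence $\RG(Y,\cal O)=\Hom(\Poinc_0,\Poinc_0)$ has total dimension $|Z|$, which proves (a). Let $\cal N_0^\circ\subset\cal N_0$ be the locus where all $\psi_\alpha$ are nonzero. We have also shown that the restriction of $\Poinc_0$ to $\Bun_G^{(\le\mu_0)}$ is a $*$-extension from $\cal N_0^\circ/T$.

\smallskip
\emph{Step 2: supports.} The hypothesis of (b) is invariant under $-w_0$, so we may prove the vanishing for the dual bundle instead. By \eqref{eq-cs}, up to a shift,
$$
\RG(Y,\cal V_D^*)=\Hom(\Poinc_D,\Poinc_0)=\Hom(\exp,p_D^!\Poinc_0).
$$
We will show that $p_D^!\Poinc_0=0$.

Put $\nu:=\deg D$ and $\mu:=\mu_0-\nu$, and let $\mu^+$ be the dominant Weyl conjugate of $\mu$. A bundle $\cal P$ in the image of $p_D$ has a $B$-reduction of degree $\mu$. Let $E$ be the irreducible $G$-module of highest weight $\varpi$. The reduction filters $E_{\cal P}$ with line bundle subquotients of degree at most $\langle\varpi,\mu^+\rangle$. If $\cal P$ has Harder--Narasimhan type $\eta$, then $E_{\cal P}$ has a subbundle of slope $\langle\varpi,\eta\rangle$. Letting $\varpi$ vary, we get $\eta\le\mu^+$. So $p_D$ lands in $\Bun_G^{(\le\mu^+)}$.

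If this open substack misses $\cal N_0/T$, we are done. Otherwise $\mu_0\le\mu^+$. For a Weyl-invariant Euclidean inner product, we have
$$
(\mu^+-\mu_0,\ \mu^++\mu_0)=|\mu|^2-|\mu_0|^2=-(\nu,\ 2\mu_0-\nu)\le0.
$$
As $\mu^++\mu_0$ is regular dominant, this forces $\mu^+=\mu_0$. Thus $\mu=w\mu_0$ for some $w$ in the Weyl group, and $w\ne1$ since $\nu\neq0$.

\smallskip
\emph{Step 3: the case $\mu=w\mu_0$.} By Step 1 and base change, it suffices to show that the image of $p_D$ misses $\cal N_0^\circ/T$. Suppose that $\cal P$ has a reduction $\cal P_B\in\cal N_0$ and a second reduction $\cal P_B'$ of degree $\mu$.

Take $\varpi$ regular and choose a full $B$-stable flag $E_\bullet$ in $E$. The first reduction gives a line subbundle $L\subset E_{\cal P}$ of degree $\langle\varpi,\mu_0\rangle$. Let $m$ be minimal such that $L\subset(E_m)_{\cal P_B'}$, and let $\varpi'$ be the weight of $E_m/E_{m-1}$. Then $L$ has a nonzero map to $(E_m/E_{m-1})_{\cal P'_B}$, a line bundle of degree $\langle\varpi',w\mu_0\rangle$. Since $\mu_0$ is regular, this is possible only if $\varpi'=w\varpi$, and then the map is an isomorphism.

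It follows that the two reductions are in relative position $w$ at every point of $X$. So $\cal P_B$ is induced from $B\cap w^{-1}Bw$. Choose a simple root $\alpha$ with $w\alpha<0$. It is not a root of this subgroup, and therefore $\psi_\alpha(\cal P_B)=0$.
\end{proof}

The proposition applies over every algebraically closed extension of $k$. A quasi-coherent complex on a variety vanishes if all its derived geometric fibers do. So we may apply the proposition in families. Call $\lambda\in\Lambda$ \emph{admissible} if it is dominant and $\lambda\le\mu_0$.

\begin{cor}\label{cor-exceptional}
If $\lambda$ is admissible, then $\cal V_\lambda^\chi\in\QCoh(X)\otimes\QCoh(Y)$ is exceptional.
\end{cor}
\begin{proof}
The module $\op{End}(V^\lambda)$ is the sum of $k$ and of modules $V^\nu$ with $0\ne\nu\le2\mu_0$. So the pushforward of $\cal End(\cal V_\lambda^\chi)$ to $X$ is $\cal O_X$. Now use the projection formula.
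\end{proof}

\begin{cor}\label{cor-tangent}
Let $\mathbb T$ be the tangent complex of $Y$. Then
$$
\RG(Y,\mathbb T)=0,\qquad\RG(Y,\mathbb T^{\otimes2})\cong\op H^*_{\dR}(X)^{\oplus s|Z|}.
$$
\end{cor}
\begin{proof}
We have $\mathbb T=\RG_{\dR}(X,\check{\fr g}_\sigma)[1]$, where $\sigma$ is the universal local system. Hence $\RG(Y,\mathbb T^{\otimes n})=\RG_{\dR}(X^n,\cal F_n)[n]$, where $\cal F_n$ is the left crystal on $X^n$ obtained by pushing forward $\check{\fr g}_\sigma^{\boxtimes n}$ along $Y$.

Every root of $\check G$ is $\le2\rho\le\mu_0$. By Proposition \ref{prop-vanishing}, $\cal F_1=0$, and $\cal F_2$ vanishes off the diagonal. Moreover, the pullback of $\cal F_2$ to the diagonal is the constant crystal with fiber $(\check{\fr g}\otimes\check{\fr g})^{\check G}\otimes\RG(Y,\cal O)$, which has dimension $s|Z|$. By Kashiwara's lemma, $\cal F_2$ is a sum of $s|Z|$ copies of the local cohomology complex of $\cal O_{X^2}$ along the diagonal. The de Rham cohomology of that complex is $\op H^*_{\dR}(X)[-2]$.
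\end{proof}

\subsection{Local systems with extra automorphisms}

\begin{lem}\label{lem-codim}
There is an open substack $Y^\circ\subset Y$, with complement of codimension $\ge3$, on which all automorphism groups are equal to $Z(\check G)$.
\end{lem}
\begin{proof}
We may take $k=\mathbb C$. By the Riemann--Hilbert correspondence, it suffices to bound the corresponding locus in the representation variety $\op{Rep}(\check G)$ of $\pi_1(X)$, which has pure dimension $(2g-1)\dim\check G$. This variety is finite over the product of those for the simple adjoint quotients. So we may assume that $\check G$ is simple and adjoint, of rank $\ell$.

Let $K$ be a linear algebraic group, possibly disconnected, whose unipotent radical has dimension $u$. For fixed $y,z\in K$, the solutions of $xyx^{-1}=zy$ form a coset of the centralizer of $y$, if there are any. So the dimension of any fiber of the commutator map $K^2\to K$ is at most that of the variety of commuting pairs. When $u=0$, the latter is at most $\dim K+\op{rk}K$, because the conjugacy classes come in finitely many families of dimension $\le\op{rk}K$. In general, projecting to the reductive quotient gives the bound $\dim K+u+\op{rk}K$. The standard presentation of $\pi_1(X)$ now yields
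$$
\dim\op{Rep}(K)\le(2g-1)\dim K+u+\op{rk}K.
$$

A representation with a nontrivial automorphism lands in the centralizer $K$ of some $\gamma\ne1$ which is semisimple or unipotent. There are finitely many such $K$ up to conjugacy. Put $\delta:=\dim\check G/K$. The conjugates of $\op{Rep}(K)$ sweep out a locus of codimension at least
\begin{equation}\label{eq-codim}
(2g-2)\delta-u-\op{rk}K\ \ge\ 2\delta-u-\op{rk}K.
\end{equation}

Suppose that $\gamma$ is semisimple, and put $\fr p:=(\op{Ad}\gamma-1)\check{\fr g}$. Then $\fr p+[\fr p,\fr p]$ is a nonzero ideal, so the roots that are nontrivial on $\gamma$ span a space of dimension $\ell$. Thus $\delta\ge2\ell$. Since $u=0$, the bound \eqref{eq-codim} is at least $3\ell$.

Suppose that $\gamma$ is unipotent. Then $\op{rk}K\le\ell-1$. Also $\delta\ge2h^\vee-2\ge2\ell$, where $h^\vee$ is the dual Coxeter number and $2h^\vee-2$ is the dimension of the minimal nilpotent orbit. In the Jacobson--Morozov grading, $u\le\dim\check{\fr g}_{\ge1}$ and $\delta=\dim\check{\fr g}_{\ge1}+\dim\check{\fr g}_{\ge2}$, so $u\le\delta-1$. The bound \eqref{eq-codim} is therefore at least $\ell+2$.
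\end{proof}

\subsection{Hochschild cohomology}

\begin{prop}\label{prop-hh}
We have $\dim\HH^0\le|\Pi|$, $\HH^1=0$, and $\dim\HH^2\le s|\Pi|$.
\end{prop}
\begin{proof}
Let $\Delta$ be the diagonal of $Y$, and set $\cal H:=\Delta^*\Delta_*\cal O_Y$. This is a connective commutative algebra in $\QCoh(Y)$, and $\HH^i=\Ext^i(\cal H,\cal O_Y)$. Its relative spectrum is the derived inertia stack of $Y$.

Each $z\in Z(\check G)$ defines an augmentation of $\cal H$, with cotangent fiber $\mathbb T^*[1]$. Let $\cal H_z$ be the quotient of $\cal H$ by the third step of the derived adic filtration at this augmentation. It is an iterated extension of the complexes $\op{Sym}^n(\mathbb T^*[1])$ for $n=0,1,2$. Put
$$
\cal J:=\op{Fib}\Big(\cal H\to\prod_z\cal H_z\Big).
$$
The sections $z$ of the inertia stack are disjoint, so the displayed map is surjective on $\op H^0$. Hence $\cal J$ is connective.

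The stack $Y^\circ$ is smooth and Deligne--Mumford, with inertia $Z(\check G)\times Y^\circ$. By the Hochschild--Kostant--Rosenberg theorem, $\cal J|_{Y^\circ}$ lies in degrees $\le-3$. Write $j:Y^\circ\to Y$ for the inclusion. Then $\Hom(\cal J,j_*\cal O_{Y^\circ})$ lies in degrees $\ge3$. Since $Y$ is Cohen--Macaulay, Lemma \ref{lem-codim} shows that the fiber of $\cal O_Y\to j_*\cal O_{Y^\circ}$ also lies in degrees $\ge3$. Therefore $\Ext^i(\cal J,\cal O_Y)=0$ for $i\le2$.

The dual of $\op{Sym}^n(\mathbb T^*[1])$ is a direct summand of $\mathbb T^{\otimes n}[-n]$. Hence, for $i\le2$,
$$
\dim\HH^i\le|Z(\check G)|\cdot\sum_{n=0}^2\dim\op H^{i-n}(Y,\mathbb T^{\otimes n}).
$$
Now apply Proposition \ref{prop-vanishing}(a) and Corollary \ref{cor-tangent}, and note that $|Z(\check G)|\cdot|Z|=|\Pi|$.
\end{proof}

\section{Two computations of the conformal weight}\label{sec-weights}

In this section, $\lambda$ is admissible and $\chi\in Z^\vee$. Let $e(\lambda,\chi)\in\Pi$ be the pair formed by the class of $\mu_0-\lambda$ and by $\chi$. We write $\Phi_0$ also for $\op{id}\otimes\Phi_0$. This functor is again fully faithful, because $\Phi_0$ has a continuous right adjoint. By Corollary \ref{cor-exceptional}, both $\cal V_\lambda^\chi$ and $\Phi_0(\cal V_\lambda^\chi)$ are exceptional.

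\subsection{The automorphic side}

\begin{prop}\label{prop-wt-aut}
The object $\Phi_0(\cal V_\lambda^\chi)$ lifts to $\QCoh(X)\otimes\cal C_{\mathbf b}$. Its conformal weight is $-q_{b_e}(\lambda)$, where $e=e(\lambda,\chi)$.
\end{prop}
\begin{proof}
By \eqref{eq-cs-family}, we may replace the object by the $\chi$-summand of $(p_\lambda)_!\exp$. This summand lies in the factor indexed by $e$. Write $b_e=\sum a_j\Kil_j$.

Over $\cal N_{\lambda x}$, the bundle $(\fr g_j)_{\cal P}$ has a filtration whose subquotients are a trivial bundle and the line bundles $\omega_X^m(-nx)$. Here $m=\langle\alpha,\rho\rangle$, $n=\langle\alpha,\lambda\rangle$, and $\alpha$ runs through the roots of $\fr g_j$. Filtering by the order of vanishing at $x$, we obtain an isomorphism of line bundles in the variable $x$:
$$
\det\RG(X,\omega_X^m(-nx))^{-1}\cong\omega_{X,x}^{\,mn+n(n-1)/2}.
$$
It holds for all integers $m,n$. In the sum of the exponents over $\alpha$, the terms $n/2$ cancel. What remains is
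$$
\Kil_j(\lambda,\rho)+\tfrac12\Kil_j(\lambda,\lambda)=q_{\Kil_j}(\lambda).
$$
Thus each line bundle $\omega_X^{-q_{\Kil_j}(\lambda)}\boxtimes\cal L_j$ becomes trivial on $\cal N_\lambda$. So does the twisting
$$
\prod_j\big(\omega_X^{-q_{\Kil_j}(\lambda)}\boxtimes\cal L_j\big)^{a_j}=\omega_X^{-q_{b_e}(\lambda)}\boxtimes\prod_j\cal L_j^{a_j}.
$$

Consequently, $p_\lambda^!$ takes modules for this twisting to $\cal D\Mod(\cal N_\lambda)\otimes R$. By Lemma \ref{lem-devissage}(c), its left adjoint is defined on $\exp\otimes R$ and produces a lift of $(p_\lambda)_!\exp$. Along $X$, this lift is a module over the differential operators on $\omega_X^{-q_{b_e}(\lambda)}$. Its $\chi$-summand therefore has the asserted weight.
\end{proof}

\subsection{The spectral side}

\begin{prop}\label{prop-wt-spec}
The object $\cal V_\lambda^\chi$ lifts to $\QCoh(X)\otimes\cal Q_b$. Its conformal weight is $-q_b(\lambda)$.
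\end{prop}

\subsubsection{}
We deduce this from a calculation at finite level. Let $V^\lambda_{\cal P}$ be the vector bundle on $X\times\Bun_{\check G}$ associated to the universal bundle.

\begin{lem}\label{lem-kz}
Let $\check\kappa$ be a level for $\check G$, over an algebraically closed extension of $k$, such that $\check\kappa-\crit$ is nondegenerate. Let $M:=\mathbf{ind}(V^\lambda_{\cal P})\in\QCoh(X)\otimes\cal D\Mod^{\check\kappa}(\Bun_{\check G})$. Then
$$
\op{at}(M)=h\cdot\op{at}(\omega_X)\otimes\op{id}_M,\qquad h:=\tfrac12(\check\kappa-\crit)^{-1}(\lambda,\lambda+2\rho).
$$
\end{lem}
\begin{proof}
This is the Sugawara construction (see \cite[Chapters 17, 18]{FB04}). We give the argument in order to fix the sign.

For $g\ge2$, the derived cotangent stack of $\Bun_{\check G}$ is classical \cite[\S2.1]{BD}. The order filtration then shows that $M$ lies in degree zero and is flat over $X$. For a point $x\in X(A)$ with values in a ring $A$, the fiber $M_x$ is the localization of the Weyl module $\mathbb V_x$ of level $\check\kappa$ induced from $V^\lambda$. The formal disc at $x$, the Kac--Moody algebra, and the localization functor depend only on $x$ modulo nilpotents. The module $\mathbb V_x$ does depend on $x$: for $J\in\check{\fr g}$ and $\varphi$ regular on the disc, $J\otimes\varphi$ acts on $V^\lambda$ by $\varphi(x)J$.

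To a regular vector field $\xi$ on the disc, the Sugawara construction attaches an operator $L_\xi$, which is $A$-linear in $\xi$ and satisfies
$$
[L_\xi,J\otimes\varphi]=-J\otimes\xi(\varphi).
$$
If $\xi=(at+\cdots)\partial_t$ in a coordinate $t$ centered at $x$, then $L_\xi$ acts on $V^\lambda$ by $ah$.

Now let $\op{Spec}A\subset X$ be open, $x$ the tautological point, and $\xi$ a vector field on $\op{Spec}A$. Put $x':=x+\varepsilon\xi$, where $\varepsilon^2=0$. For $v\in V^\lambda$, the commutation relation gives
$$
(J\otimes\varphi)(1+\varepsilon L_\xi)v=\varphi(x')\,(1+\varepsilon L_\xi)Jv.
$$
So $v\mapsto(1+\varepsilon L_\xi)v$ extends to an isomorphism $\mathbb V_{x'}\cong\mathbb V_x[\varepsilon]$. Its localization sends the value $m(x')$ of a section of $M$ to $m(x)+\varepsilon\nabla_\xi m$. The operator $\nabla_\xi$ so defined commutes with the differential operators on $\Bun_{\check G}$. For $f\in A$, it satisfies
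$$
\nabla_\xi(fm)=\xi(f)m+f\nabla_\xi m,\qquad\nabla_{f\xi}=f\nabla_\xi+h\,\xi(f).
$$
The second identity holds because $L_{(f-f(x))\xi}$ acts on $V^\lambda$ by $h\,\xi(f)$.

The Lie derivative on $\omega_X$ obeys the same identities with $h=1$. Hence nowhere vanishing vector fields give local connections on both $M$ and $\omega_X$, and the difference cocycle for $M$ is $h$ times that for $\omega_X$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop-wt-spec}}
Work with the universal family over $S\times U$. Let $M$ be the object induced from the restriction of $V^\lambda_{\cal P}$ to the component of $U$ indexed by $\chi$. It is compact by (Z1). By (Z2), its fiber at $0\in S$ is $\cal V_\lambda^\chi$. In view of Corollary \ref{cor-generation}, its base changes provide the required lifts.

Regard $q_b(\lambda)$ as a linear function on $S$, and consider the class
$$
\zeta:=\op{at}(M)+q_b(\lambda)\op{at}(\omega_X)\otimes\op{id}_M\in\Ext^1(M,\omega_X\otimes M).
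$$
Since $M$ is compact, this $k[S]$-module commutes with flat base change. At the geometric generic point of $S$, we can apply (Z3) and Lemma \ref{lem-kz}. There $h=-q_b(\lambda)$ by \eqref{eq-dual-level}, so $\zeta$ becomes zero. Thus $f\zeta=0$ for some nonzero $f\in k[S]$.

Let $R_n$ be the ring of functions on the $n$th infinitesimal neighborhood of $0\in S$. Since $\cal V_\lambda^\chi$ is exceptional, the corresponding $\Ext^1$ over $R_n$ is canonically $R_n$. The images of $\zeta$ thus define an element of $\lim R_n$ which is killed by $f$. This ring is a power series ring containing $k[S]$, so the element is zero. This proves the proposition over each $R_n$. The general case follows by base change.\qed

\subsection{The weights determine the level} The second half of \eqref{eq-star} is used only in the following lemma.

\begin{lem}\label{lem-span}
Fix a class in $\pi_1(G)$. As $\lambda$ runs through the admissible elements of this class, the linear functions $b\mapsto q_b(\lambda)$ span $S^*$.
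\end{lem}
\begin{proof}
We use coordinates with respect to the fundamental weights of $\check{\fr g}$. A dominant weight whose coordinates are all $\le2g-2$ is admissible. The given class contains a weight $\lambda_0$ whose component in each simple factor is zero or minuscule, so that its coordinates are $\le1$. Let $\theta_j$ be the dominant short root of the $j$th simple factor of $\check{\fr g}$. Its coordinates are $\le1$ if that factor has rank $\ge2$. In rank one, its coordinate is $2$.

Suppose that $b=\sum a_j\Kil_j$ is killed by all the functions in question. If $\lambda_0+\theta_j$ is admissible, then
$$
0=q_b(\lambda_0+\theta_j)-q_b(\lambda_0)=a_j\big(\Kil_j(\lambda_0,\theta_j)+q_{\Kil_j}(\theta_j)\big).
$$
The last factor is a positive number, so $a_j=0$. This covers every $j$, except when $g=2$, the $j$th factor has rank one, and $\lambda_0$ has a nonzero component in it. By \eqref{eq-star}, there is at most one such $j$. For that index, $0=q_b(\lambda_0)=a_jq_{\Kil_j}(\lambda_0)$ with $q_{\Kil_j}(\lambda_0)>0$. Hence $b=0$.
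\end{proof}

\section{Quantizing the Langlands equivalence}\label{sec-proof}

In this section, we first treat an arbitrary deformation of $\QCoh(Y)$, and then specialize to Zhao's family.

\subsection{Every deformation is a change of level}

\begin{prop}\label{prop-main}
Let $\cal A$ be a deformation of $\QCoh(Y)$ over $R$. There is a unique $\mathbf b\in\fr m\otimes S^\Pi$ such that $\Phi_0$ extends to an $R$-linear functor $\Phi:\cal A\to\cal C_{\mathbf b}$. The extension is unique up to isomorphism, and it is an equivalence onto the subcategory of objects with tempered reduction. For all admissible $\lambda$ and all $\chi$, the object $\cal V_\lambda^\chi$ lifts to $\QCoh(X)\otimes\cal A$, and
\begin{equation}\label{eq-match}
\op{wt}_{\cal A}(\cal V_\lambda^\chi)=-q_{b_{e(\lambda,\chi)}}(\lambda).
\end{equation}
\end{prop}
\begin{proof}
Suppose first that $\mathbf b$ and $\Phi$ exist. Lemma \ref{lem-devissage}(b) shows that $\Phi$ is fully faithful, with the stated image. The same lemma applies to $\op{id}\otimes\Phi$. So the lift constructed in Proposition \ref{prop-wt-aut} comes from a lift of $\cal V_\lambda^\chi$. Functors preserve Atiyah classes, and \eqref{eq-match} follows. By Lemma \ref{lem-weight}, its left-hand side depends only on $\cal A$. Lemma \ref{lem-span} now shows that $\mathbf b$ is unique.

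Next we show that $\op{KS}$ is bijective. Suppose that $\op{KS}(\beta)=0$. By Lemma \ref{lem-obstruction}, $\Phi_0$ extends to a functor from the constant deformation over $k[\varepsilon]/(\varepsilon^2)$ to $\cal C_{\varepsilon\beta}$. It also extends to the level zero. The uniqueness just proved gives $\beta=0$. Thus $\op{KS}$ is injective, and it is bijective because $\dim\HH^2\le s|\Pi|=\dim S^\Pi$ by Proposition \ref{prop-hh}.

Finally, factor $R\to k$ into small extensions. At each step, Lemma \ref{lem-obstruction}(b) provides exactly one lift of the level for which the obstruction vanishes. The functor then lifts, and it does so uniquely because $\HH^1=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-a}}

\subsubsection{}
By Corollary \ref{cor-generation}, $\cal Q_b$ is a deformation of $\QCoh(Y)$. Let $\mathbf b$ be the level attached to it by Proposition \ref{prop-main}. Comparing \eqref{eq-match} with Proposition \ref{prop-wt-spec}, we get
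$$
q_{b_{e(\lambda,\chi)}}(\lambda)=q_b(\lambda)
$$
for all admissible $\lambda$ and all $\chi$. By Lemma \ref{lem-span}, $b_e=b$ for every $e$. This proves (a), and the uniqueness of $\Phi_b$.

The inductive construction lifts a given extension over $R_n$ to one over $R_{n+1}$. We thus obtain a compatible system of functors over the formal completion of $S$ at $0$. The construction below is then compatible with base change as well.

\subsubsection{}
By Lemma \ref{lem-devissage}(a), $\Phi_b$ preserves compact objects. Its right adjoint $\Psi_b:\cal C_b\to\cal Q_b$ is therefore continuous. It follows that $\Psi_b$ is $R$-linear and commutes with base change. By \S\ref{sec-glc}, its reduction $\Psi_0$ identifies the compact objects of $\cal C_0$ with $\op{Coh}_{\Nilp}(Y)$.

\begin{lem}\label{lem-compact}
The functor $\Psi_b$ identifies the category of compact objects of $\cal C_b$ with the category of objects of $\cal Q_b$ whose reduction lies in $\op{Coh}_{\Nilp}(Y)$.
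\end{lem}
\begin{proof}
Lemma \ref{lem-devissage}(a,b) shows that $\Psi_b$ maps the first category fully faithfully into the second. The same holds after base change to any of the algebras $R^\sharp$.

We prove essential surjectivity by induction along a small extension $R'\to R$. Let $\cal F\in\cal Q_{b'}$ have reduction in $\op{Coh}_{\Nilp}(Y)$. By induction, $\cal F_R=\Psi_b(\cal M_R)$ and $\overline{\cal F}=\Psi_0(\cal M_0)$ for compact objects $\cal M_R$ and $\cal M_0$. The objects $\cal F_R$ and $\overline{\cal F}$ are identified over $R^\sharp$. By full faithfulness, this identification comes from one between $\cal M_R$ and $\cal M_0$ over $R^\sharp$.

Lemma \ref{lem-patching} glues these to an object $\cal M\in\cal C_{b'}$, which is compact by Lemma \ref{lem-devissage}(a). The objects $\Psi_{b'}(\cal M)$ and $\cal F$ have the same gluing data. They are isomorphic by the first assertion of Lemma \ref{lem-patching}.
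\end{proof}

\subsubsection{}
Since $\cal C_b$ is compactly generated, the equivalence of Lemma \ref{lem-compact} extends to an equivalence $\mathbb L_G^{(b)}:\cal C_b\to\cal Q_b^{\op{ren}}$. By construction, the composition
$$
\cal C_0\xrightarrow{\ \sim\ }\cal Q_b^{\op{ren}}\otimes_Rk\longrightarrow\op{IndCoh}_{\Nilp}(Y)
$$
agrees with $\mathbb L_G$ on compact objects, and hence everywhere. So the second arrow is an equivalence.

For uniqueness, let $\mathbb L'$ be another such equivalence. The inclusion of compact objects gives an embedding $\cal Q_b\to\cal Q_b^{\op{ren}}$. Its composition with the inverse of $\mathbb L'$ extends $\Phi_0$, so it is isomorphic to $\Phi_b$. Passing to right adjoints shows that $\mathbb L'$ agrees with $\Psi_b$ on compact objects. This completes the proof of Theorem \ref{thm-a}.\qed

\subsection{Proof of Theorem \ref{thm-b}}
The image of $\Phi_0$ is closed under direct summands. Hence the factors $\cal C_0^e$ induce a decomposition of $\QCoh(Y)$ into $|\Pi|$ factors. The blocks give another such decomposition. In both of them every factor is nonzero, since it contains the restriction of some $\cal V_{\lambda x}$ to some $Y^\chi$. As $\dim\HH^0\le|\Pi|$, both are the decomposition by the primitive idempotents of $\HH^0$. So they coincide, and we may index the blocks by $\Pi$.

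By Theorem \ref{thm-a}(a), $\Phi_b$ identifies $\cal Q_b^e$ with $\cal C_b^e\cap\cal C_b^{\op{temp}}$. Thus $\cal Q_b^e$ is a direct factor of $\cal Q_b$, and it is a deformation of $\cal Q_0^e$.

Now let $\cal A^e$ be any deformation of $\cal Q_0^e$. Let $\cal A$ be its product with the constant deformations of the other blocks. Proposition \ref{prop-main} gives a level $\mathbf b$ and equivalences of deformations
$$
\cal A^e\cong\cal C_{b_e}^e\cap\cal C_{b_e}^{\op{temp}}\cong\cal Q_{b_e}^e.
$$
Conversely, if $\cal A^e\cong\cal Q_b^e$, then $\Phi_0$ extends to a functor from $\cal A$ to the category with level $b$ on the factor $e$ and level $0$ on the others. The uniqueness in Proposition \ref{prop-main} gives $b=b_e$.\qed

\end{document}
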